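# Optimal simulations between the black-white, black and reversible pebble games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose an $n$-vertex DAG can be pebbled with $k$ black and white pebbles. We prove that it can be pebbled with $O(k\log n/\log\log n)$ black pebbles, and reversibly with $O(k\log n)$ pebbles. Both bounds are optimal up to a constant factor, and both hold with the depth of the DAG in place of $n$. The previous simulations of black-white by black pebbling, and of black by reversible pebbling, each squared the number of pebbles. In particular, the separations of Wilber and of Chan, Lauria, Nordström and Vinyals are best possible.

## 1. Introduction

Let $G$ be a DAG with $n$ vertices and a unique sink $z$. Its *depth* $D\le n$ is the largest number of vertices on a directed path. In-degrees are unrestricted. Each vertex holds at most one pebble, and a vertex is *ready* if all its predecessors hold pebbles.

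- In the **black game**, a pebble may be placed on a ready vertex and removed at any time.
- In the **reversible game** [B89], a pebble may be placed or removed only when its vertex is ready.
- The **black-white game** [CS76] adds white pebbles to the black game. A white pebble may be placed at any time, and removed only when its vertex is ready.

All games start with no pebbles. The first two end with a single pebble, on $z$. A black-white pebbling must pebble $z$ at some time and end with no pebbles. The *price* of $G$ is the least number of pebbles that suffices. The three prices satisfy
$$\mathrm{BW}(G)\le \mathrm{Black}(G)\le \mathrm{Rev}(G).$$
They model nondeterministic, deterministic and reversible space. We determine how far apart they can be.

### Previous results

**Black versus black-white.** Meyer auf der Heide [M81] proved $\mathrm{Black}(G)=O(\mathrm{BW}(G)^2)$, the pebbling analogue of Savitch's theorem. Wilber [W88] constructed DAGs of size polynomial in $s$ with black-white price $O(s)$ and black price $\Omega(s\log s/\log\log s)$. Kalyanasundaram and Schnitger [KS91] constructed DAGs $G_s$ with
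$$\mathrm{BW}(G_s)\le 3s+1,\qquad \mathrm{Black}(G_s)\ge s^2,\qquad |V(G_s)|=\exp(\Theta(s\log s)); \tag{1}$$
see also the survey [N13]. This left open whether DAGs of size polynomial in $s$ admit a quadratic separation, or any separation larger than Wilber's.

**Reversible versus black.** Bennett's method [B89, K04] turns a black pebbling with $s$ pebbles and $T$ moves into a reversible one with $O(s\log T)$ pebbles. Since one may assume $T\le n^{O(s)}$, this gives $\mathrm{Rev}(G)=O(\mathrm{Black}(G)^2\log n)$. The best separation is due to Chan, Lauria, Nordström and Vinyals [CLNV15]. For every $s=O(n^{1/2-\varepsilon})$, they give DAGs of size $\Theta(n)$ and in-degree 2 with black price $O(s)$ and reversible price $\Omega(s\log n)$.

### New results

We close both gaps. Logarithms are binary unless a base is shown.

**Theorem 1.** Let $G$ have depth $D$ and black-white price $k$.

(a) $\mathrm{Rev}(G)\le 80k(\log D+6)$.

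(b) For every integer $b\ge2$, $\mathrm{Black}(G)\le 1200k\,(b+\lceil\log_b (15D)\rceil)$. For $D\ge16$, the choice $b=\lceil\sqrt{\log D}\rceil$ gives
$$\mathrm{Black}(G)=O\!\left(k\,\frac{\log D}{\log\log D}\right).$$

Together with the separations above, this determines the largest possible ratios over DAGs with at most $n$ vertices:
$$\max\frac{\mathrm{Black}}{\mathrm{BW}}=\Theta\!\left(\frac{\log n}{\log\log n}\right),\qquad \max\frac{\mathrm{Rev}}{\mathrm{Black}}=\Theta(\log n),\qquad \max\frac{\mathrm{Rev}}{\mathrm{BW}}=\Theta(\log n).$$

We also obtain the exact order of growth in terms of both price and depth.

**Theorem 2.** Let $k$ and $D$ exceed an absolute constant. Among DAGs with black-white price at most $k$ and depth at most $D$, the largest reversible price is $\Theta(k\log D)$, and the largest black price is
$$\Theta\!\left(k\cdot\min\left\{k,\ \frac{\log D}{\log\log D}\right\}\right).$$

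Section 7 gives consequences for resolution.

### The method and its sources

A pebbling with $k$ pebbles may be exponentially long, so Bennett's binary search over time is too expensive. We need a different measure of time.

A related idea appears in the *visit* method of Bilardi and De Stefani [BD22]. They observe that a pebbling, however much it recomputes, gives rise to a repetition-free traversal of the reversed DAG whose boundary is covered by pebbles. They split such traversals into segments according to the sizes of vertex cuts, and derive lower bounds on space and I/O.

For our upper bounds, the repetition-free object is a family of disjoint directed paths, each carrying a pebble throughout some time interval. Each path has at most $D$ vertices, so the family provides a clock with $O(D)$ ticks, however long the interval is. Where no such family exists, Menger's theorem provides a small cut. For part (b), we also construct a chain of sets resembling a segmented visit and read it backwards as a black pebbling (Lemma 9).

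The use of disjoint paths to measure progress, with costs charged to the number of paths, follows Hatzel, Joret, Micek, Pilipczuk, Ueckerdt and Walczak [H+23]. They bound the treedepth of an undirected graph in terms of its pathwidth and its longest path. Their proof uses linked path decompositions and a bound on the length of undirected paths, whereas here only directed paths are known to be short.

The proof of Theorem 1 uses no outside result except Menger's theorem.

## 2. Tokens and positions

Fix a black-white pebbling of $G$ with $k$ pebbles. Index its configurations by consecutive integers, called *times*, and let the configuration be empty at all other integers. An *interval* always means an interval of integers, and a *path* always means a directed path, possibly with one vertex.

A *token* is one pebble, from its placement to its removal. Its *lifetime* is the interval of times at which it is on the graph. At these times it is *alive*. The *anchor* $a(x)$ of a token $x$ is the first time of its lifetime if $x$ is black, and the last if $x$ is white. In both cases, the vertex under $x$ is ready at time $a(x)$.

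Define a digraph $H$ on the tokens. There is an edge $y\to x$ if $y$ is alive at time $a(x)$ and sits on a predecessor of the vertex under $x$. Paths in $H$ project to paths in $G$, so:

- $H$ is acyclic, and each path has at most $D$ tokens.
- At most $k$ tokens are alive at any time.
- A token $x$ and all its predecessors are alive at time $a(x)$.

Adjacent tokens have intersecting lifetimes. Hence the union of the lifetimes along any path is an interval. A path *crosses* an interval $J$ if this union contains $J$.

A *position* is a pair $(v,Y)$, where $v$ is a token and $Y$ is a set of other tokens, each having a path to $v$ inside $Y\cup\{v\}$. Its *load* is the largest number of tokens of $Y$ alive at one time. Its *span* is the union of the lifetimes of the tokens of $Y$. Its anchor is $a(v)$.

Throughout, $\rho$ denotes either $\mathrm{Black}$ or $\mathrm{Rev}$. Write $\rho(v,Y)$ for the price of the induced DAG $H[Y\cup\{v\}]$, whose unique sink is $v$. Thus $\rho(v,\emptyset)=1$.

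**Lemma 3.** Some position $(v,Y)$ of load at most $k$ satisfies $\rho(G)\le\rho(v,Y)$.

*Proof.* Let $v$ be a token on $z$, and let $Y$ be its set of proper ancestors in $H$. Take a pebbling of $H[Y\cup\{v\}]$ and replace each configuration by its set of underlying vertices. Every token has a predecessor on each predecessor of its vertex, so a ready token projects to a ready vertex. Each move therefore becomes a legal move or no move at all. ∎

**Lemma 4.** If $Y\neq\emptyset$, the span of $(v,Y)$ is an interval containing $a(v)$. For every time $t$ in the span, some path in $Y$ crosses the interval with endpoints $t$ and $a(v)$.

*Proof.* A token of $Y$ alive at $t$ has a path in $Y$ to a predecessor of $v$. That predecessor is alive at $a(v)$. ∎

We say that $(v,Y)$ *reduces at cost $c$* to a position $(u,Y')$ if
$$Y'\subseteq Y\qquad\text{and}\qquad \rho(v,Y)\le c+\rho(u,Y').$$
Reductions compose, and their costs add. A reduction never increases the load or the span, though it may change the anchor.

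**Lemma 5 (deletion).** For any set $C$ of tokens, $(v,Y)$ reduces at cost $|C|$ to a position $(u,Y')$ with $Y'\cap C=\emptyset$.

*Proof.* We may assume $C\subseteq Y$. For $u\in C\cup\{v\}$, let $Y_u$ consist of the tokens $y\ne u$ that have a path to $u$ in $Y\cup\{v\}$ avoiding $C\setminus\{u\}$. Then $(u,Y_u)$ is a position and $Y_u\subseteq Y\setminus C$. Within $Y\cup\{v\}$, every predecessor of a token of $Y_u\cup\{u\}$ either lies in $Y_u$ or is a proper ancestor of $u$ in $C$.

Process the tokens $u\in C\cup\{v\}$ in topological order. For each, run an optimal pebbling of $(u,Y_u)$ and leave the pebble on $u$. Then clear $C$. In the reversible game, do this by undoing the pebblings of the members of $C$ in reverse order. All moves are legal, and at most $|C|+\max_u\rho(u,Y_u)$ pebbles are used. Choose $u$ attaining the maximum. ∎

We call this reduction *deleting* $C$.

## 3. Clocks, cells and probes

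Fix an integer $w\ge1$, and consider positions $(v,Y)$ of load at most $w$.

For $1\le\ell\le w$, an interval $J$ is *$\ell$-removable* if there is a set $C$ of at most $\ell$ tokens such that, at each time in $J$, at most $w-\ell$ tokens of $Y\setminus C$ are alive. A single time is always $\ell$-removable. So is an interval throughout which some $\ell$ tokens of $Y$ stay alive.

An *$\ell$-clock* is a family of at most $15D$ disjoint $\ell$-removable intervals, called *ticks*, that covers the span. With $w$ fixed, a clock remains a clock when $Y$ shrinks.

Every position of load at most $w$ has a 1-clock. Indeed, by Lemma 4, the span is covered by the lifetimes of the tokens on at most two paths in $Y$. There are at most $2D$ such lifetimes, and each is 1-removable. Trim them to make them disjoint.

### Cells

Fix $\ell\le w$ and a position $(v_0,Y_0)$ of load at most $w$, with $Y_0\ne\emptyset$. Call a nonempty interval *thick* if it is crossed by each of $4\ell$ vertex-disjoint paths in $Y_0$.

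Partition the integers into *cells* as follows. Each time before the span is a cell by itself. From there on, each cell is the shortest nonempty interval that begins just after the preceding cell and is not thick. Such an interval exists because thick intervals lie inside the span.

Thus no cell is thick, and a cell without its last time is either thick or empty.

**Lemma 6.**

(i) Every cell has a *cut*: a set of fewer than $8\ell$ tokens that meets every path in $Y_0$ crossing the cell.

(ii) Let $(v,Y)$ be a position with $Y\subseteq Y_0$. Suppose its span lies in five consecutive cells, at least one of which contains more than one time. Then $2\ell\le w$, and $(v,Y)$ has a $2\ell$-clock.

*Proof.* (i) Let $S$ and $T$ be the sets of tokens of $Y_0$ alive at the first and last times of the cell. A path crosses the cell exactly when it contains a subpath from $S$ to $T$ or from $T$ to $S$. The cell is not thick, so there are fewer than $4\ell$ disjoint paths of either kind. Apply Menger's theorem in each direction and take the union of the two separators.

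(ii) A cell with more than one time contains a thick interval. At each time of that interval, at least $4\ell$ tokens of $Y_0$ are alive. Hence $w\ge4\ell$.

We claim that every thick interval $J$ splits into at most $2D$ intervals that are $2\ell$-removable for $Y_0$. Let $Z$ be the union of $4\ell$ disjoint paths crossing $J$. Then $|Z|\le4\ell D$, and at least $4\ell$ tokens of $Z$ are alive at each time in $J$.

Partition $J$ from left to right into longest possible intervals throughout which some $2\ell$ tokens of $Z$ stay alive. Each piece is $2\ell$-removable. Consider a piece $[s,t]$ other than the last. Of the at least $4\ell$ tokens of $Z$ alive at $s$, fewer than $2\ell$ are still alive at $t+1$. So more than $2\ell$ tokens of $Z$ end their lifetimes in $[s,t]$. There are therefore fewer than $2D$ such pieces, which proves the claim.

Treat the last time of each cell as one more piece. Five cells then split into at most $5(2D+1)\le15D$ intervals that are $2\ell$-removable for $Y_0$, and hence for $Y$. ∎

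Fix one cut for each cell. Call a position *promoted* if $2\ell\le w$ and it has a $2\ell$-clock.

**Lemma 7 (probing).** Let $(v,Y)$ be a position with $Y\subseteq Y_0$, and let $m$ be any time. Then $(v,Y)$ reduces at cost $40\ell$ to a position that is promoted or whose span does not contain $m$.

*Proof.* Let $J_{-2},J_{-1},J_0,J_1,J_2$ be consecutive cells with $m\in J_0$. Delete their five cuts, obtaining a position $(u,Y')$. No path in $Y'$ crosses any of these cells.

Suppose the new span contains $m$. Then $J_0\ne\{m\}$, because a single token alive at $m$ would cross $\{m\}$.

By Lemma 4, the new anchor lies in $J_{-1}\cup J_0\cup J_1$. Otherwise some path in $Y'$ would cross $J_{-1}$ or $J_1$. By Lemma 4 again, the new span lies in $J_{-2}\cup\dots\cup J_2$. Otherwise some path in $Y'$ would cross $J_{-2}$ or $J_2$. Lemma 6(ii) now shows that the position is promoted. ∎

Spans are intervals. So unless a probe promotes the position, it confines the span to one side of $m$. Its cost depends only on $\ell$, regardless of how many tokens are alive at $m$.

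## 4. The induction and the reversible bound

Set
$$K=\begin{cases}40\lceil\log(15D)\rceil+1&\text{if }\rho=\mathrm{Rev},\\[2pt] 594\,(b+\lceil\log_b(15D)\rceil)&\text{if }\rho=\mathrm{Black}.\end{cases}$$

**Proposition 8.** Let $1\le\ell\le w$. A position of load at most $w$ with an $\ell$-clock reduces at cost $K\ell$ to a position that is promoted or has load at most $w-\ell$.

*Proof of Theorem 1 from Proposition 8.* We show by induction on $w$ that every position of load at most $w$ has price at most $2Kw+1$. If $w=0$, then $Y=\emptyset$ and the price is 1.

For $w\ge1$, start with a 1-clock. Apply Proposition 8 with $\ell=1,2,4,\dots$, keeping $w$ fixed, for as long as the outcome is a promotion. Promotion requires $2\ell\le w$, so at some level $\ell\le w$ we obtain load at most $w-\ell$. The total cost is
$$K(1+2+4+\dots+\ell)<2K\ell.$$
By induction, the original price is at most $2K\ell+2K(w-\ell)+1=2Kw+1$.

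Lemma 3 now gives $\rho(G)\le2Kk+1$. This implies both stated bounds, using $\lceil\log(15D)\rceil\le\log D+5$ for part (a). ∎

*Proof of Proposition 8 for $\rho=\mathrm{Rev}$.* The case $Y=\emptyset$ is trivial. Otherwise, form the cells of the given position at level $\ell$.

Suppose $N\ge2$ ticks meet the current span. Order them from left to right and probe the last time of tick number $\lfloor N/2\rfloor$. Either the position is promoted, and we stop, or at most $\lceil N/2\rceil$ ticks meet the new span.

After at most $\lceil\log(15D)\rceil$ probes without a promotion, the span lies in one tick. This tick is $\ell$-removable, so deleting at most $\ell$ more tokens leaves load at most $w-\ell$. The total cost is at most $K\ell$. ∎

This proves Theorem 1(a).

## 5. The black bound

In the black game, we replace binary search by $b$-way search, still at cost $O(\ell)$ per step. A step may fail to narrow the span, but then it lowers the load.

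The tool is a backward pass through a chain of sets. Given a position $(v,Y)$, put $X=Y\cup\{v\}$. For $A\subseteq X$, define its *boundary*
$$\partial A=\{y\in X\setminus A:\ y\text{ has an edge into }A\}.$$
In the terminology of [BD22], this is the boundary of the visited set $A$ in the reversed DAG under the singleton rule.

**Lemma 9 (backward pass).** Let $\rho=\mathrm{Black}$. Suppose $X=A_0\supseteq A_1\supseteq\dots\supseteq A_e\ni v$ and $|\partial A_f|\le s$ for all $f$. Then $(v,Y)$ reduces at cost $2s$ to a position $(u,Y')$ such that, for some $f$,
$$Y'\subseteq A_f,\qquad\text{and either } f=e \text{ or } u\in A_f\cap\partial A_{f+1}.$$

*Proof.* For $u\in A_f$, let $Y_{f,u}$ be the set of proper ancestors of $u$ in $H[A_f]$. Within $X$, every predecessor of a token of $Y_{f,u}\cup\{u\}$ lies in $Y_{f,u}\cup\partial A_f$. So while holding pebbles on $\partial A_f$, we can pebble $u$ with at most $\mathrm{Black}(u,Y_{f,u})$ further pebbles. Any other pebbles that we wish to hold can stay in place: we skip the moves on their tokens.

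Begin with $\partial A_0=\emptyset$. Suppose we hold $\partial A_f$, where $f<e$. Since
$$\partial A_{f+1}\subseteq\partial A_f\cup(A_f\cap\partial A_{f+1}),$$
we can pebble the missing members of $\partial A_{f+1}$ one at a time, and then discard all pebbles outside $\partial A_{f+1}$. Finally, holding $\partial A_e$, we pebble $v$.

At most $2s$ pebbles are ever held outside the current sub-pebbling. Choose the most expensive sub-pebbling. ∎

Return to the setting of Section 3, with $w$, $\ell$, $Y_0$ and the cells fixed.

**Lemma 10 ($b$-way search).** Let $\rho=\mathrm{Black}$, and let $(v,Y)$ be a position with $Y\subseteq Y_0$ and load $w'\ge1$. Partition its span into nonempty intervals $W_1,\dots,W_p$, called *blocks* and ordered from left to right, where $p\le b$. Put
$$\delta=\min\{w',\lceil\ell/b\rceil\}.$$
Then $(v,Y)$ reduces at cost $593\ell$ to a position that is promoted, or has its span inside one block, or has load at most $w'-\delta$.

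*Proof.* Number the tokens of $H$ in a topological order, and call these numbers *heights*. Heights are distinct and increase along paths.

**Step 1: choose a height threshold for each block.**

For a time $t$, let $\theta(t)$ be the $(w'-\delta+1)$-st smallest height among the tokens of $Y$ alive at $t$. Put $\theta(t)=\infty$ if there are too few such tokens. Choose $m_i\in W_i$ minimizing $\theta$ on $W_i$, and put $\theta_i=\theta(m_i)$.

For each $i$, at most $\delta-1$ tokens of $Y$ alive at $m_i$ have height greater than $\theta_i$. Delete all these tokens, at cost at most $b(\delta-1)<\ell$. Rename the resulting position $(v,Y)$, keeping the blocks, the times $m_i$ and the thresholds unchanged. We now have:

- **(P1)** Every token of $Y$ alive at $m_i$ has height at most $\theta_i$.
- **(P2)** At each time in $W_i$, at most $w'-\delta$ living tokens of $Y$ have height less than $\theta_i$.

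If $Y=\emptyset$, we are done. Otherwise, put $X=Y\cup\{v\}$, and let $W_g$ be the block containing the anchor $a=a(v)$.

**Step 2: construct nested sets with small boundaries.**

For $1\le i<g$, let $\tau_i$ be the cell containing $m_i$, and let $\sigma_i=[s_i,t_i]$ be the cell just before $\tau_i$. Then $t_i<m_i<a$.

Let $C_i$ consist of the tokens of $Y$ that belong to the cut of $\sigma_i$ and whose lifetimes begin at or before $t_i$. Let $L_i$ be the set of tokens with a path to $v$ in $X\setminus C_i$, including $v$ itself. Put $L_0=X$. These sets have four properties.

**(L1)** *We have $\partial L_i\subseteq C_i$, so $|\partial L_i|<8\ell$.*

A token of $X\setminus C_i$ with an edge into $L_i$ belongs to $L_i$.

**(L2)** *Every token of $L_i\setminus\{v\}$ begins its lifetime after $s_i$.*

Suppose $y\in L_i\setminus\{v\}$ begins at or before $s_i$. It has a path in $Y\setminus C_i$ to a predecessor of $v$, and this path crosses $[s_i,a]$. Stop the path at its first token alive at $t_i$. The shortened path crosses $\sigma_i$.

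If there are earlier tokens on this path, their lifetimes form an interval that begins by $s_i$ and does not contain $t_i$, so it lies before $t_i$. Hence every token of the shortened path begins at or before $t_i$. The path meets the cut of $\sigma_i$, and therefore meets $C_i$. This is a contradiction.

**(L3)** *We have $L_0\supseteq L_1\supseteq\dots\supseteq L_{g-1}$.*

Let $1\le i<j<g$. If $\sigma_i=\sigma_j$, then $L_i=L_j$. Otherwise $t_i<s_j$, so (L2) gives $L_j\cap C_i=\emptyset$. Every token of $L_j$ has a path to $v$ inside $L_j$, and hence belongs to $L_i$.

**(L4)** *Every token of $\partial L_i$ has height at most $\theta_i$.*

By (L1), such a token begins its lifetime before $m_i$. Its path in $Y$ to a predecessor of $v$ therefore contains a token alive at $m_i$. Apply (P1) and the fact that heights increase along paths.

This construction is symmetric under reversal of time. For $g<j\le p$, let $\tau_j$ be the cell containing $m_j$, and let $\sigma_j$ be the cell just after $\tau_j$. Exchanging the beginnings and ends of lifetimes gives sets
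$$X=R_{p+1}\supseteq R_p\supseteq\dots\supseteq R_{g+1}\ni v.$$
For $g<j\le p$, the boundary $\partial R_j$ has fewer than $8\ell$ tokens, all of height at most $\theta_j$. Every token of $R_j\setminus\{v\}$ ends its lifetime before the last time of $\sigma_j$.

For $0\le i<g<j\le p+1$, put $A(i,j)=L_i\cap R_j$. Its boundary lies in $\partial L_i\cup\partial R_j$, so it has fewer than $16\ell$ tokens. By (L2) and its mirror image, the lifetimes of the tokens of $A(i,j)\setminus\{v\}$ lie in
$$\sigma_i\cup\tau_i\cup(W_i\cup W_{i+1}\cup\dots\cup W_j)\cup\tau_j\cup\sigma_j. \tag{2}$$
Here and below, blocks and cells with index $0$ or $p+1$ are omitted.

**Step 3: pass through these sets in order of threshold.**

Start with $(i,j)=(0,p+1)$. Call an index $r$ *interior* if $i<r<j$ and $r\ne g$. While an interior index exists, choose one with the smallest $\theta_r$. Replace $i$ by $r$ if $r<g$, and replace $j$ by $r$ if $r>g$.

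The successive sets $A(i,j)$ form a decreasing chain starting at $X$, and all contain $v$. Apply Lemma 9 to this chain, at cost $32\ell$. We obtain a position $(u,Y')$ with $Y'\subseteq A(i,j)$ for one of the pairs $(i,j)$.

We claim that at most $w'-\delta$ tokens of $Y'$ are alive at any time in a block whose index is interior for this pair.

If the pair is the last one, there are no interior indices. Otherwise, let $r$ be the index chosen next. By symmetry, suppose $r<g$. Lemma 9 gives $u\in A(i,j)\cap\partial A(r,j)$. Since $u\in R_j$, it follows that $u\in\partial L_r$. By (L4), $u$ has height at most $\theta_r$.

Every token of $Y'$ is a proper ancestor of $u$, so its height is strictly less than $\theta_r$. By the choice of $r$, we have $\theta_r\le\theta_{r'}$ for every interior index $r'$. The claim follows from (P2).

By the claim and (2), every time at which more than $w'-\delta$ tokens of $Y'$ are alive lies in one of at most seven intervals:
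$$W_i,\quad W_g,\quad W_j,\quad \sigma_i,\quad \tau_i,\quad \tau_j,\quad \sigma_j. \tag{3}$$

**Step 4: separate the seven intervals.**

Probe both endpoints of each interval in (3), stopping if a probe promotes the position. This costs at most $14\cdot40\ell=560\ell$.

If no probe promotes, the final span is empty or is an interval avoiding all these endpoints. One of the following therefore holds.

- The span is disjoint from all the intervals in (3). Then the load is at most $w'-\delta$.
- The span lies in one of the three blocks.
- The span is nonempty and lies in one of the four cells, avoiding its endpoints. That cell contains more than one time, so the position is promoted by Lemma 6(ii).

The total cost is at most $\ell+32\ell+560\ell=593\ell$. ∎

*Proof of Proposition 8 for $\rho=\mathrm{Black}$.* We may assume $Y\ne\emptyset$. Form the cells of the given position at level $\ell$. Stop as soon as the current position is promoted or has load at most $w-\ell$.

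Let $N$ be the number of ticks meeting the current span. While $N\ge2$, group consecutive ticks to partition the span into at most $b$ blocks, each meeting at most $\lceil N/b\rceil$ ticks. Apply Lemma 10. Unless the position is promoted, one of two things happens.

- The span falls inside one block, so $N$ becomes at most $\lceil N/b\rceil$. After $\lceil\log_b(15D)\rceil$ such outcomes, $N\le1$.
- The load falls by at least $\ell/b$, or becomes zero. After $b$ such outcomes, it is at most $w-\ell$.

Neither $N$ nor the load ever increases. Hence Lemma 10 is applied at most $b+\lceil\log_b(15D)\rceil$ times.

If we have not stopped, the span now lies in one tick. Deleting at most $\ell$ tokens leaves load at most $w-\ell$. The total cost is at most
$$593\ell\,(b+\lceil\log_b(15D)\rceil)+\ell\le K\ell.\qquad ∎$$

This completes the proof of Theorem 1.

## 6. Optimality

*Proof of Theorem 2.* The upper bounds follow from Theorem 1 and the bound $\mathrm{Black}(G)=O(k^2)$ of [M81]. For the lower bounds, we scale known examples.

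Form $G[q]$ by replacing each vertex of $G$ with $q$ copies and each edge with all $q^2$ edges between the corresponding copies. Add a new sink whose predecessors are the copies of $z$. The depth increases by one. Performing each move on all copies shows that
$$\mathrm{BW}(G[q])\le q\,\mathrm{BW}(G)+1.$$

In a black or reversible pebbling of $G[q]$, call a vertex of $G$ *full* if all its copies are pebbled. A vertex can become full only while all its predecessors are full. In the reversible game, the same holds when it ceases to be full. The sets of full vertices thus form a legal sequence of configurations on $G$. This sequence reaches $z$ and uses at most $1/q$ times as many pebbles.

In the black game, we can then discard all pebbles except the one on $z$. In the reversible game, we stop at the first placement on $z$ and undo the earlier moves, using at most one extra pebble. Hence
$$\mathrm{Black}(G[q])\ge q\,\mathrm{Black}(G),\qquad \mathrm{Rev}(G[q])\ge q\,(\mathrm{Rev}(G)-1).$$

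For the reversible bound, let $G$ be the path on $D-1$ vertices. Its black-white price is at most 2, and its reversible price is $\Theta(\log D)$ [B89, LV96]. Take $q=\lfloor(k-1)/2\rfloor$.

For the black bound, use the DAG $G_s$ from (1). Choose
$$s=\Theta\bigl(\min\{k,\ \log D/\log\log D\}\bigr)$$
small enough that $3s+2\le k$ and $G_s$ has fewer than $D$ vertices. Take $q=\lfloor(k-1)/(3s+1)\rfloor$. Then $G_s[q]$ has depth at most $D$, black-white price at most $k$, and black price at least $qs^2=\Omega(ks)$. ∎

## 7. Consequences

**Two-player games.** Chan [C13] proved that the reversible price equals the prices of the Dymond–Tompa and Raz–McKenzie games. These prices therefore lie between $\mathrm{BW}(G)$ and $O(\mathrm{BW}(G)\log n)$. So does the blue price of Jaser and Torán [JT26], which lies between the black and reversible prices.

**Tree-like resolution space.** Consider a resolution refutation $\pi$ of a CNF formula $F$, given as a sequence of axiom downloads, inferences and erasures. Its *clause space* is the largest number of clauses held at once. Its derivation DAG $G_\pi$ has one vertex for each download or inference used to derive the empty clause.

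Torán and Wörz [TW20] proved that $F$ has a tree-like refutation in clause space $\mathrm{Rev}(G_\pi)+O(1)$. They deduced the bound $O(s\log T)$ when $\pi$ has clause space $s$ and $T$ steps. We can replace the number of steps by the depth.

**Corollary 11.** If $F$ has a resolution refutation in clause space $s$ whose derivation DAG has depth $D$, then $F$ has a tree-like refutation in clause space $O(s\log(D+1))$. In particular, for formulas in $N\ge2$ variables, tree-like clause space is at most $O(\log N)$ times the clause space in regular resolution.

*Proof.* The refutation gives a black pebbling of $G_\pi$ with at most $s$ pebbles. Apply Theorem 1(a) and the cited bound. In a regular refutation, no variable is resolved twice along a path, so $D\le N+1$. ∎

**Pebbling formulas.** For DAGs $G$ of bounded in-degree, the XOR-substituted pebbling formula has clause space $\Omega(\mathrm{BW}(G))$ [BN11] and tree-like clause space $\Theta(\mathrm{Rev}(G))$ [TW20]. Torán and Wörz used these formulas to separate the two measures by a logarithmic factor. Theorem 1(a) shows that no choice of $G$ gives an asymptotically larger factor.

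## References

[B89] C. H. Bennett. Time/space trade-offs for reversible computation. *SIAM J. Comput.* 18, 1989.

[BD22] G. Bilardi and L. De Stefani. The DAG visit approach for pebbling and I/O lower bounds. *FSTTCS*, 2022.

[BN11] E. Ben-Sasson and J. Nordström. Understanding space in proof complexity: separations and trade-offs via substitutions. *ICS*, 2011. arXiv:1008.1789.

[C13] S. M. Chan. Just a pebble game. *CCC*, 2013.

[CLNV15] S. M. Chan, M. Lauria, J. Nordström and M. Vinyals. Hardness of approximation in PSPACE and separation results for pebble games. *FOCS*, 2015. arXiv:2305.19104.

[CS76] S. A. Cook and R. Sethi. Storage requirements for deterministic polynomial time recognizable languages. *J. Comput. Syst. Sci.* 13, 1976.

[H+23] M. Hatzel, G. Joret, P. Micek, M. Pilipczuk, T. Ueckerdt and B. Walczak. Tight bound on treedepth in terms of pathwidth and longest path. arXiv:2302.02995, 2023.

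[JT26] L.-M. Jaser and J. Torán. The blue pebbling cost and the space in tree-like and negative Resolution. arXiv:2608.06443, 2026.

[K04] R. Královič. Time and space complexity of reversible pebbling. *RAIRO Theor. Inform. Appl.* 38, 2004.

[KS91] B. Kalyanasundaram and G. Schnitger. On the power of white pebbles. *Combinatorica* 11, 1991.

[LV96] M. Li and P. Vitányi. Reversibility and adiabatic computation: trading time and space for energy. *Proc. R. Soc. Lond. A* 452, 1996.

[M81] F. Meyer auf der Heide. A comparison of two variations of a pebble game on graphs. *Theor. Comput. Sci.* 13, 1981.

[N13] J. Nordström. Pebble games, proof complexity, and time-space trade-offs. *Log. Methods Comput. Sci.* 9, 2013. arXiv:1307.3913.

[TW20] J. Torán and F. Wörz. Reversible pebble games and the relation between tree-like and general resolution space. *STACS*, 2020. Extended version: ECCC TR19-097.

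[W88] R. Wilber. White pebbles help. *J. Comput. Syst. Sci.* 36, 1988.
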